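# Twisted sums and C\*-algebras: Ulam stability in the theory of quasi-linear functionals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given a Banach space $X$, one can ask whether every approximately additive homogeneous functional on $X$ is close to a linear one. If so, $X$ is called a $\mathcal K$-space. Kalton and Roberts proved in 1983 that abelian C\*-algebras are $\mathcal K$-spaces. We prove that all C\*-algebras are, with a universal constant. The same holds for the disc algebra and $H^\infty$, and we characterize the Banach lattices which are $\mathcal K$-spaces. We deduce a stable form of Gleason's theorem and, under Forcing Axioms, a linear lifting theorem for reduced products of matrix algebras.

## 1. Introduction

This paper concerns the interaction between the stability theory of approximate maps and the three-space problem for local convexity. In both subjects the difficulty is to obtain estimates that do not depend on the dimension. Our results relate to two topics:

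1. the study of twisted sums of Banach spaces;
2. the use of Ulam stability in the rigidity theory of corona algebras.

**(1)** A Banach space $X$ is a *$\mathcal K$-space* if every quasi-Banach space $Z$ having a line $L$ with $Z/L\cong X$ is locally convex. Equivalently, every quasi-linear functional on $X$ is at bounded distance from a linear one (see §2.1). Kalton [K1], Ribe [Ri] and Roberts showed that $\ell_1$ is not a $\mathcal K$-space, and Kalton proved that spaces of nontrivial type are. Kalton and Roberts [KR] then proved that quotients of $\mathscr L_\infty$-spaces are $\mathcal K$-spaces. These results suggest the following (see [K2]).

**Question 1 (Kalton).** Is $X$ a $\mathcal K$-space if and only if $X^*$ has finite cotype?

The condition is necessary. The natural test cases for its sufficiency are the noncommutative C\*-algebras and the disc algebra, whose duals have cotype 2 ([TJ], [B]). To the best of our knowledge both have remained open, the first even for $\mathcal K(H)$ and $\mathcal B(H)$. See [CC] for an account of the subject.

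**(2)** Building on work of Farah [F], McKenney and Vignati proved that approximate $^*$-homomorphisms from a finite-dimensional C\*-algebra are close to $^*$-homomorphisms, uniformly in the dimension ([V, Chapter 4], [MV1]; see [AFT] for recent developments). They average against an invariant measure, which reduces the error at a dimension-free cost, and then iterate. In [V, Chapter 5] stability is applied to the approximate maps that appear as coordinates of an exact map on a reduced product.

Our argument resembles this scheme, but concerns maps which are only approximately linear. The Haar measure of the unitary group is of no use for these. We use the edge measure of an expander, whose invariance under reversal of edges provides the cancellation. Our main result is the following.

**Theorem 2.** *Every C\*-algebra is a $\mathcal K$-space. More precisely, there is a universal constant $C$ with the following property. If $A$ is a C\*-algebra and $F\colon A\to\mathbb C$ is homogeneous and satisfies*
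$$|F(x+y)-F(x)-F(y)|\le \delta(\|x\|+\|y\|),$$
*then there is a linear $\ell\colon A\to\mathbb C$ with $|F(x)-\ell(x)|\le C\delta\|x\|$ for all $x\in A$.*

The method also settles the second test case, and answers Question 1 for lattices.

**Theorem 3.** *The disc algebra and $H^\infty$ are $\mathcal K$-spaces.*

**Theorem 4.** *If the unit ball of $X^*$ embeds uniformly into a Hilbert space, then $X$ is a $\mathcal K$-space. A real Banach lattice $X$ is a $\mathcal K$-space if and only if $X^*$ has finite cotype.*

We do not answer Question 1 for arbitrary Banach spaces.

Passing to reduced products, we obtain two consequences. For $M=\ell_\infty^n$, the first is the theorem of [KR] on nearly additive set functions.

**Theorem 5.** *There is a universal constant $C$ with the following property. Let $M$ be a von Neumann algebra with no summand of type $\mathrm I_2$. Let $\mu$ be a bounded real function on the projections of $M$ such that $|\mu(p+q)-\mu(p)-\mu(q)|\le\epsilon$ whenever $pq=0$. Then there is $\ell\in M^*$ with $|\mu(p)-\ell(p)|\le C\epsilon$ for every projection $p$.*

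**Theorem 6.** *Assume $\mathrm{OCA}_\infty$ and $\mathrm{MA}_{\aleph_1}$. Every conditional expectation from $\prod M_{k(n)}/\bigoplus M_{k(n)}$ onto $\ell_\infty/c_0$ is induced by a sequence of states on the algebras $M_{k(n)}$.*

Several ingredients have earlier sources. Expanding graphs, in the form of concentrators, are the main tool of [KR]. Lemma 3.4 is a known type of nonlinear spectral gap estimate (see [O], [Mi], [Che]), and Lemma 3.5 is a variant of the uniform continuity of noncommutative Mazur maps [Ra]. We include proofs of both. The analytic cut-off functions in Lemma 3.6 come from the work of Bourgain, Kislyakov and Xu (see [B], [Ki]). The new steps are the passage from vector-valued flows to $\mathcal K$-spaces (Theorem 3.2 and Lemma 3.3) and the expander estimate for $H^\infty$ (Lemma 3.6).

### 1.1 Structure of the paper

Notation is fixed in §2. In §3 we state a general stability theorem and four lemmas, and derive Theorems 2–4 from them. The deferred proofs occupy §4. Theorems 5 and 6 are proved in §5, and §6 lists some open questions. Only §5.2 uses axioms beyond ZFC.

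## 2. Preliminaries and Notation

We write $X_{\le1}$ for the unit ball of a Banach space $X$, and $A_{sa}$ for the self-adjoint part of a C\*-algebra $A$. A *uniform embedding* is an injection $T$ such that $T$ and $T^{-1}$ are uniformly continuous.

### 2.1 Approximate maps

**Definition 2.1.** A scalar function $F$ on $X$ is *$\delta$-quasi-linear* if $F(tx)=tF(x)$ for all scalars $t$ and
$$|F(x+y)-F(x)-F(y)|\le\delta(\|x\|+\|y\|).$$
We write $\kappa(X)\le C$ if for every such $F$ there is a linear, not necessarily continuous, $\ell$ with $|F(x)-\ell(x)|\le C\delta\|x\|$ for all $x$.

A Banach space is a $\mathcal K$-space if and only if $\kappa(X)\le C$ for some $C$ (see [K1], [CC]).

For a complex space it suffices to bound $\kappa$ of the underlying real space. Indeed, if $\ell_0$ approximates $\operatorname{Re}F$, then $\ell(x)=\ell_0(x)-i\ell_0(ix)$ approximates $F$ with the same constant.

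For a real space $X$, call $f\colon X_{\le1}\to\mathbb R$ *$\epsilon$-linear* if
$$|f(sx+ty)-sf(x)-tf(y)|\le\epsilon\qquad(x,y\in X_{\le1},\ |s|+|t|\le1).$$

**Lemma 2.2.** *If $\kappa(X)\le C$ and $f$ is $\epsilon$-linear, there is a linear $\ell$ with $|f-\ell|\le(2C+1)\epsilon$ on $X_{\le1}$.*

*Proof.* Choose a unit vector $e$ on each line and set $F(te)=tf(e)$. Then $|F-f|\le\epsilon$ on $X_{\le1}$. Let $x=se$ and $y=te'$, with $e,e'$ among the chosen vectors and $|s|+|t|=1$. Then
$$|F(x+y)-F(x)-F(y)|\le\epsilon+|f(se+te')-sf(e)-tf(e')|\le2\epsilon.$$
By homogeneity $F$ is $2\epsilon$-quasi-linear, and Definition 2.1 gives $\ell$. ∎

### 2.2 Expanders

A *network* is a finite set $V$ together with a symmetric stochastic matrix $P=(P(v,u))_{v,u\in V}$. Its *size* is $|V|$, and its *degree* is the largest number of nonzero entries in a row.

We write $\mathbb E_v$ and $\mathbb E_{u,v}$ for the uniform averages over $V$ and $V^2$, and
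$$\mathbb E_{u\sim v}\,g(v,u)=\frac1{|V|}\sum_{v,u}P(v,u)g(v,u).$$
For a scalar function $g$ on $V$, let $\|g\|_2^2=\mathbb E_v|g_v|^2$. A network is a *$\lambda$-expander* if $\|Pg\|_2\le\lambda\|g\|_2$ whenever $\mathbb E_vg_v=0$.

For every $\lambda>0$ there is $d(\lambda)$ such that there are arbitrarily large $\lambda$-expanders of degree at most $d(\lambda)$. To see this, take a power of the lazy random walk on any family of expander graphs [HLW].

On a $\frac12$-expander, every $g$ with values in a Hilbert space satisfies
$$\mathbb E_{u,v}\|g_u-g_v\|^2\le2\,\mathbb E_{u\sim v}\|g_u-g_v\|^2.\tag{1}$$
Indeed, if $g$ has mean zero, the left side is $2\langle g,g\rangle$ and the right side is $4\langle g,(1-P)g\rangle$.

### 2.3 The status of Question 1

| Class of spaces | $\mathcal K$-space? |
|---|---|
| $X^*$ without finite cotype | No: [K1], [Ri] |
| Spaces of nontrivial type | Yes: [K1] |
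| Quotients of $\mathscr L_\infty$-spaces | Yes: [KR] |
| C\*-algebras | Yes: Theorem 2 |
| The disc algebra and $H^\infty$ | Yes: Theorem 3 |
| Lattices with $X^*$ of finite cotype | Yes: Theorem 4 |
| General $X$ with $X^*$ of finite cotype | Unknown |

The first row holds because such an $X$ contains the spaces $\ell_1^n$ uniformly complemented.

## 3. A stability theorem I: statements

Fix a Banach space $X$ and a network $(V,P)$. A *flow* is a function $z\colon V^2\to X$ with $z(v,u)=-z(u,v)$. Its *divergence* is the element of $X^V$ given by
$$(\operatorname{div}z)_v=\sum_uP(v,u)z(v,u).$$
Flows and elements of $X^V$ carry the supremum norm. We call $x\in X^V$ *centered* if $\sum_vx_v=0$. Since $P$ is symmetric, every divergence is centered.

**Definition 3.1.** $X$ is *$(d,L)$-balanced* if there are arbitrarily large networks of degree at most $d$ on which every centered $x\in X^V$ with $\|x\|\le1$ can be written as
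$$x=\operatorname{div}z+y,\qquad\|z\|\le L,\quad\|y\|\le\tfrac34.$$

Thus a bounded exchange between neighbours reduces the size of a centered family by a fixed factor. This is the step that we iterate.

**Theorem 3.2.** *If $X$ is $(d,L)$-balanced, then $\kappa(X)\le4dL$.*

The four lemmas below verify the hypothesis of Theorem 3.2. Their proofs, and that of the theorem, are given in §4.

**Lemma 3.3.** *Let $Y$ be either $X^*$ or an isometric predual of $X$. Let $x\in X^V$, and suppose that for every $\phi\in Y^V$*
$$\operatorname{Re}\mathbb E_v\langle\phi_v,x_v\rangle\le\tfrac12\mathbb E_v\|\phi_v\|+L\,\mathbb E_{u\sim v}\|\phi_u-\phi_v\|.\tag{$*$}$$
*Then $x=\operatorname{div}z+y$ with $\|z\|\le2L$ and $\|y\|\le\frac23$.*

**Lemma 3.4.** *Suppose that $Y_{\le1}$ embeds uniformly into a Hilbert space. There is $L$, depending only on the moduli of the embedding and of its inverse, such that on every $\frac12$-expander*
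$$\mathbb E_{u,v}\|\phi_u-\phi_v\|\le L\,\mathbb E_{u\sim v}\|\phi_u-\phi_v\|\qquad(\phi\in Y^V).\tag{2}$$

**Lemma 3.5.** *If $A$ is a C\*-algebra, then $(A^*)_{\le1}$ embeds uniformly into a Hilbert space, with moduli independent of $A$.*

**Lemma 3.6.** *Let $X=H^\infty$ and $Y=L^1(\mathbb T)/H^1_0$. On a $\frac1{48}$-expander, every centered $x$ with $\|x\|\le1$ satisfies $(*)$ with $L=4$.*

We first draw the conclusions.

*Proof of Theorem 4.* Suppose that $Y=X^*$ satisfies (2) on all $\frac12$-expanders. If $x$ is centered and $\|x\|\le1$, then
$$\operatorname{Re}\mathbb E_v\langle\phi_v,x_v\rangle=\operatorname{Re}\mathbb E_{u,v}\langle\phi_v-\phi_u,x_v\rangle\le L\,\mathbb E_{u\sim v}\|\phi_u-\phi_v\|.$$
Hence $(*)$ holds. By Lemma 3.3 and Theorem 3.2,
$$\kappa(X)\le8\,d(\tfrac12)\,L.\tag{3}$$
Together with Lemma 3.4, this proves the first assertion.

Now let $X$ be a Banach lattice with $X^*$ of finite cotype. We use the theorem of Chaatit [Cha], which extends [OS]. It states that the unit sphere of an infinite-dimensional Banach lattice with a weak unit and finite cotype is uniformly homeomorphic to the sphere of an $L^1$-space. Compose with the Mazur map and extend radially. It follows that the ball of every separable Banach lattice of finite cotype embeds uniformly into a Hilbert space, the finite-dimensional case being trivial.

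If (2) failed in $X^*$ for every $L$, countably many vectors would witness this. They would lie in a separable closed sublattice of $X^*$, contradicting Lemma 3.4. So (3) applies. The converse is the first row of the table in §2.3. ∎

*Proof of Theorem 2.* By Lemmas 3.4 and 3.5, inequality (2) holds in $A^*$ with a universal $L$. Apply (3). ∎

**Remark 3.7.** The dual of the real space $A_{sa}$ is the Hermitian part of $A^*$. Therefore the same universal bound holds for $\kappa(A_{sa})$.

*Proof of Theorem 3.* By Lemmas 3.6 and 3.3, $H^\infty$ is $(d(\frac1{48}),8)$-balanced.

Let $x$ be a centered family in the unit ball of the disc algebra. In $H^\infty$, write $x=\operatorname{div}z+y$ with $\|z\|\le8$ and $\|y\|\le\frac23$. For $r<1$ put $h_r(\zeta)=h(r\zeta)$. Then
$$x=\operatorname{div}z_r+(y_r+x-x_r)$$
is a decomposition in the disc algebra, and $\|y_r+x-x_r\|\le\frac34$ when $r$ is close to $1$. So the disc algebra is balanced as well. Apply Theorem 3.2. ∎

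## 4. A stability theorem II: proofs

### 4.1 The proof of Theorem 3.2

We may assume that the scalars are real. Fix a $\delta$-quasi-linear $F$ and put $C=4dL$. By induction on $k$,
$$\Big|F\Big(\sum_{i=1}^ky_i\Big)-\sum_{i=1}^kF(y_i)\Big|\le(k-1)\,\delta\sum_{i=1}^k\|y_i\|.\tag{4}$$

**Claim 4.1.** *On each network given by Definition 3.1, every centered $x$ with $\|x\|\le1$ satisfies $|\mathbb E_vF(x_v)|\le C\delta$.*

*Proof.* In a decomposition $x=\operatorname{div}z+y$ the remainder $y$ is centered, so we can decompose $\frac43y$ in the same way. Iterating, and summing the flows with weights $(\frac34)^j$, we obtain a flow $z$ with
$$x=\operatorname{div}z,\qquad\|z\|\le4L.$$
Each $x_v$ is now the sum of at most $d$ vectors $P(v,u)z(v,u)$, whose norms add up to at most $4L$. By (4) and homogeneity,
$$\Big|F(x_v)-\sum_uP(v,u)F(z(v,u))\Big|\le C\delta.$$
Average over $v$. Since $P$ is symmetric and $F(z(v,u))=-F(z(u,v))$, we have $\mathbb E_{u\sim v}F(z(v,u))=0$. The claim follows. ∎

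**Claim 4.2.** *If $x_1,\dots,x_n\in X$ and $\sum x_i=0$, then $|\sum F(x_i)|\le C\delta\sum\|x_i\|$.*

*Proof.* Suppose first that $\|x_i\|\le1$ for all $i$. On a network of size $m$ given by Definition 3.1, place $\lfloor m/n\rfloor$ copies of each $x_i$, and place $0$ on the remaining vertices. Claim 4.1 gives
$$\lfloor m/n\rfloor\,\Big|\sum F(x_i)\Big|\le C\delta m.$$
Letting $m\to\infty$, we get $|\sum F(x_i)|\le C\delta n$.

In general, discard the zero vectors and fix $t>0$. Replace $x_i$ by $k_i=\lceil\|x_i\|/t\rceil$ copies of $x_i/(k_it)$. The first case and homogeneity give
$$\Big|\sum F(x_i)\Big|\le C\delta\,t\sum k_i\le C\delta\Big(\sum\|x_i\|+nt\Big).$$
Let $t\to0$. ∎

Define
$$p(x)=\inf\Big\{\sum_i\big(F(x_i)+C\delta\|x_i\|\big)\ :\ x=\sum_ix_i\Big\},$$
where the sums are finite. Claim 4.2, applied to $x_1,\dots,x_n,-x$, shows that $p(x)\ge F(x)-C\delta\|x\|$. Hence $p$ is real-valued and sublinear.

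By the Hahn–Banach theorem there is a linear $\ell\le p$, and so $\ell(x)\le F(x)+C\delta\|x\|$. Replacing $x$ by $-x$ gives $|F(x)-\ell(x)|\le C\delta\|x\|$. ∎

### 4.2 The proof of Lemma 3.3

Consider the convex set
$$\mathcal C=\{\operatorname{div}z+y:\|z\|\le2L,\ \|y\|\le\tfrac12\}\subseteq X^V.$$
For every flow $z$,
$$\mathbb E_v\langle\phi_v,(\operatorname{div}z)_v\rangle=\tfrac12\,\mathbb E_{u\sim v}\langle\phi_v-\phi_u,z(v,u)\rangle.$$
The values of $z$ on distinct unordered pairs can be chosen independently. Therefore the supremum of $\operatorname{Re}\mathbb E_v\langle\phi_v,c_v\rangle$ over $c\in\mathcal C$ is exactly the right side of $(*)$.

If $Y=X^*$, the separation theorem places $x$ in the norm closure of $\mathcal C$. If $Y$ is a predual, then $\mathcal C$ is weak\* compact, and separation gives $x\in\mathcal C$. In both cases $x$ is within $\frac16$ of an element of $\mathcal C$, which proves the lemma. ∎

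### 4.3 The proof of Lemma 3.4

Let $T$ be the embedding. A uniformly continuous map on a ball is bounded, so the range of $T$ has finite diameter $D$. Choose $c,t>0$ such that, for $\psi,\psi'\in Y_{\le1}$,
$$\|\psi-\psi'\|\ge\tfrac18\ \Rightarrow\ \|T\psi-T\psi'\|\ge c,\qquad\quad\|\psi-\psi'\|\le t\ \Rightarrow\ \|T\psi-T\psi'\|\le\tfrac c8.$$

Let $\phi\in Y^V$ be nonconstant. Normalize it so that $\mathbb E_{u,v}\|\phi_u-\phi_v\|=1$, and put
$$\eta=\mathbb E_{u\sim v}\|\phi_u-\phi_v\|.$$
We must bound $\eta$ from below, so we may assume $\eta\le\frac18$. After subtracting a suitable value of $\phi$, we may also assume $\mathbb E_v\|\phi_v\|\le1$.

The function $g_v=(\|\phi_v\|-2)_+$ vanishes on at least half of $V$. By Cauchy–Schwarz, $(\mathbb E_v\sqrt{g_v})^2\le\frac12\mathbb E_vg_v$. Using (1) and $|\sqrt a-\sqrt b|^2\le|a-b|$, we obtain
$$\mathbb E_vg_v\le\mathbb E_{u,v}\big|\sqrt{g_u}-\sqrt{g_v}\big|^2\le2\eta.$$

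Set $\psi_v=\phi_v/\max(2,\|\phi_v\|)\in Y_{\le1}$. Radial retractions are 2-Lipschitz, so $\|\psi_u-\psi_v\|\le\|\phi_u-\phi_v\|$. Moreover $\|\phi_v-2\psi_v\|=g_v$, and therefore
$$\mathbb E_{u,v}\|\psi_u-\psi_v\|\ge\tfrac12(1-4\eta)\ge\tfrac14.$$
These distances are at most $2$, so a proportion of at least $\frac1{16}$ of the pairs satisfy $\|\psi_u-\psi_v\|\ge\frac18$. By (1) and Markov's inequality,
$$\frac{c^2}{16}\le\mathbb E_{u,v}\|T\psi_u-T\psi_v\|^2\le2\,\mathbb E_{u\sim v}\|T\psi_u-T\psi_v\|^2\le\frac{c^2}{32}+\frac{2D^2\eta}{t}.$$
Thus $\eta\ge c^2t/(64D^2)$. We can take $L=\max\{8,\ 64D^2/(c^2t)\}$. ∎

### 4.4 The proof of Lemma 3.5

Identify $A^*$ with the predual of $A^{**}$, and represent $A^{**}$ in standard form on a Hilbert space $H$. By the Powers–Størmer–Araki inequality [H, Lemma 2.10], there is a map $\rho\mapsto\xi(\rho)$ from the positive functionals to $H$ such that $\|\xi(\rho)\|^2=\|\rho\|$ and
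$$\|\xi(\rho)-\xi(\sigma)\|^2\le\|\rho-\sigma\|\le\|\xi(\rho)-\xi(\sigma)\|\,\|\xi(\rho)+\xi(\sigma)\|.\tag{5}$$

**Claim 4.3.** *If $\phi,\psi$ are Hermitian functionals of norm at most $1$ and $\|\phi-\psi\|=\eta$, then $\|\phi_+-\psi_+\|\le3\eta+2\sqrt{2\eta}$.*

*Proof.* Let $e\in A^{**}$ be the support projection of $\phi_+$, so that $\phi_+(a)=\phi(eae)$. Since $\|\phi_+\|=\max\{\phi(a):0\le a\le1\}$, and likewise for $\psi$,
$$\psi(e)\ge\|\phi_+\|-\eta\ge\|\psi_+\|-2\eta.$$
In other words, $\psi_+(1-e)+\psi_-(e)\le2\eta$. For a contraction $a$,
$$\phi_+(a)-\psi_+(a)=(\phi-\psi)(eae)-\psi_-(eae)-\psi_+\big((1-e)a+ea(1-e)\big).$$
The three terms are bounded by $\eta$, $2\eta$ and $2\sqrt{2\eta}$, the last by Cauchy–Schwarz. ∎

Write $\phi\in(A^*)_{\le1}$ as $\phi'+i\phi''$, with $\phi'$ and $\phi''$ Hermitian of norm at most $1$. Define
$$T\phi=\big(\xi(\phi'_+),\,\xi(\phi'_-),\,\xi(\phi''_+),\,\xi(\phi''_-)\big)\in H^4.$$
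Claim 4.3 and the first inequality in (5) give a universal modulus of continuity for $T$. The second inequality in (5) gives $\|\phi-\psi\|\le4\|T\phi-T\psi\|$. ∎

### 4.5 The proof of Lemma 3.6

Integrals are taken against normalized Lebesgue measure on $\mathbb T$, and the duality is $\langle f+H^1_0,h\rangle=\int fh$. Let $\mathcal H$ be the conjugation operator, which is a contraction on real $L^2$. Fix $\phi\in Y^V$ and $\epsilon>0$.

**Claim 4.4.** *Each $\phi_v$ has a representative $f_v$ for which there is $w_v\in L^2$, bounded below by a positive constant, such that*
$$|f_v|\le w_v^2,\qquad|\mathcal Hw_v|\le2w_v,\qquad\int w_v^2\le4\|\phi_v\|+\epsilon.$$

*Proof.* We use the iteration of Rubio de Francia. Choose $f_v$ of nearly minimal norm and a small $\eta>0$. Put
$$g_0=|f_v|^{1/2}+\eta,\qquad g_{n+1}=|\mathcal Hg_n|,\qquad w_v=\sum_{n\ge0}2^{-n}g_n.$$
Then $w_v\ge g_0$ and $\|w_v\|_{L^2}\le2\|g_0\|_{L^2}$. Also $|\mathcal Hw_v|\le\sum_n2^{-n}g_{n+1}\le2w_v$. ∎

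**Claim 4.5.** *For $u,v\in V$ and $h\in(H^\infty)_{\le1}$,*
$$|\langle\phi_v,h\rangle|\le3\int w_vw_u|h|+3\|\phi_v-\phi_u\|.$$

*Proof.* The function $\Psi_v=w_v+i\mathcal Hw_v$ belongs to $H^2$. Its real part is bounded below by a positive constant in the disc, and $|\Psi_v|\le3w_v$ on $\mathbb T$. Hence $q=\Psi_u/(\Psi_u+\Psi_v)$ belongs to $H^2$, and on $\mathbb T$
$$|q|\le\frac{3w_u}{w_u+w_v},\qquad|1-q|\le\frac{3w_v}{w_u+w_v}.$$
It follows that $q\in H^\infty$, that $\|1-q\|_\infty\le3$, and that
$$|q|w_v^2+|1-q|w_u^2\le3w_vw_u.$$
The claim now follows from the identity
$$\langle\phi_v,h\rangle=\int f_vqh+\int f_u(1-q)h+\langle\phi_v-\phi_u,(1-q)h\rangle.\qquad∎$$

Let $\lambda=\frac1{48}$ and $\Delta=\mathbb E_{u\sim v}\|\phi_u-\phi_v\|$. Given a centered $x$ with $\|x\|\le1$, put $y=Px$. By the symmetry of $P$,
$$|\mathbb E_v\langle\phi_v,x_v-y_v\rangle|=|\mathbb E_{u\sim v}\langle\phi_v-\phi_u,x_v\rangle|\le\Delta.\tag{6}$$
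Apply Claim 4.5 with $h=y_v$ and average over $u\sim v$. This gives
$$\mathbb E_v|\langle\phi_v,y_v\rangle|\le3\int\mathbb E_v\big[w_v\,(Pw)_v\,|y_v|\big]+3\Delta.\tag{7}$$

We estimate the integrand at almost every point of $\mathbb T$, regarding $x$, $y$ and $w$ there as scalar functions on $V$. Since $x$ has mean zero, $\|y\|_2\le\lambda$. Also $|y_v|\le1$ for all $v$. Write $Pw=\bar w+r$, where $\bar w=\mathbb E_vw_v\le\|w\|_2$ and $\|r\|_2\le\lambda\|w\|_2$. By Cauchy–Schwarz,
$$\mathbb E_v\big[w_v(Pw)_v|y_v|\big]\le\bar w\,\|w\|_2\|y\|_2+\|w\|_2\|r\|_2\le2\lambda\,\mathbb E_vw_v^2.$$
Integrate, and combine this with (6), (7) and Claim 4.4:
$$|\mathbb E_v\langle\phi_v,x_v\rangle|\le6\lambda\big(4\,\mathbb E_v\|\phi_v\|+\epsilon\big)+4\Delta.$$
Since $24\lambda=\frac12$ and $\epsilon$ is arbitrary, $(*)$ holds with $L=4$. ∎

## 5. Consequences of the stability theorem

Both applications follow the pattern of [V, §5.1]. The coordinates of a linear map on a reduced product are approximately linear, and a uniform stability theorem corrects them.

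### 5.1 Consequences I: measures on projections

We use the Mackey–Gleason theorem of Bunce and Wright [BW]. It states that a bounded finitely additive scalar measure on the projections of a von Neumann algebra with no summand of type $\mathrm I_2$ extends to a bounded linear functional.

*Proof of Theorem 5.* Suppose that no constant works. Then there are algebras $N_n$ as in the statement and bounded functions $\mu_n$, additive up to $\epsilon_n$, whose uniform distance from the bounded Hermitian functionals exceeds $n\epsilon_n$. After subtracting functionals and rescaling, we may assume that this distance is $1$, that $|\mu_n|\le2$, and that $\epsilon_n\to0$.

Let $\mathcal U$ be a free ultrafilter on $\mathbb N$. The formula $\mu((p_n))=\lim_{\mathcal U}\mu_n(p_n)$ defines a bounded finitely additive measure on the projections of $\prod N_n$. This algebra has no summand of type $\mathrm I_2$, so $\mu$ extends to a bounded linear functional $\Lambda$.

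For each self-adjoint contraction $a\in N_n$, fix a binary expansion $a=\sum_{j\ge1}2^{-j}(p_j-q_j)$ by spectral projections, and set
$$f_n(a)=\sum_{j\ge1}2^{-j}\big(\mu_n(p_j)-\mu_n(q_j)\big).$$
These series converge uniformly in $n$ and $a$. Hence, for every sequence $(a_n)$ of self-adjoint contractions,
$$\Lambda((a_n))=\lim_{\mathcal U}f_n(a_n).\tag{8}$$
By (8), $\Lambda$ vanishes on sequences which are $0$ on a set in $\mathcal U$. By continuity it vanishes whenever $\lim_{\mathcal U}\|a_n\|=0$.

Let $\epsilon_n'$ be least such that $f_n$ is $\epsilon'_n$-linear. Choose $a_n,b_n,s_n,t_n$ witnessing a defect of at least $\epsilon'_n/2$, and let $s=\lim_{\mathcal U}s_n$ and $t=\lim_{\mathcal U}t_n$. We have
$$\Lambda((s_na_n+t_nb_n))=s\Lambda((a_n))+t\Lambda((b_n)),$$
so (8) gives $\lim_{\mathcal U}\epsilon_n'=0$. Applying (8) to sequences of projections gives, in the same way,
$$\lim_{\mathcal U}\ \sup_p|f_n(p)-\mu_n(p)|=0.$$

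By Remark 3.7 and Lemma 2.2 there are linear functionals $\ell_n$ on $(N_n)_{sa}$ with $\lim_{\mathcal U}\sup|f_n-\ell_n|=0$. They are bounded because the $f_n$ are. Thus $\lim_{\mathcal U}\sup_p|\mu_n(p)-\ell_n(p)|=0$, a contradiction. ∎

### 5.2 Consequences II: linear liftings

Let $Q=\prod M_{k(n)}/\bigoplus M_{k(n)}$, and let $\pi$ denote the quotient maps. For $S\subseteq\mathbb N$, let $P_S$ be the corresponding central projection. We need the lifting theorem of [V, §5.1] (see also [MV2]) in the case where the target is $\ell_\infty/c_0$.

**Theorem 5.1 ([V]).** *Assume $\mathrm{OCA}_\infty$ and $\mathrm{MA}_{\aleph_1}$. Let $\Lambda\colon Q\to\ell_\infty/c_0$ be linear, $^*$-preserving and of norm one, and suppose that $\Lambda(\pi(xP_S))=\Lambda(\pi(x))\Lambda(\pi(P_S))$ for all $x$ and $S$. Then there are*

- *an ideal $\mathscr J$ on $\mathbb N$ which meets every uncountable almost disjoint family,*
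- *finite sets $S_j\subseteq\mathbb N$ with $\min S_j\to\infty$, and*
- *maps $\alpha_j\colon M_{k(j)}\to c_0$ whose values are supported in $S_j$,*

*such that $\alpha(x)=\sum_j\alpha_j(x_j)$ lifts $\Lambda(\pi(x))$ for every contraction $x$ with support in $\mathscr J$.*

The maps $\alpha_j$ need not be linear. The bound in Remark 3.7 is what allows us to replace them by linear ones.

*Proof of Theorem 6.* A conditional expectation $\Lambda$ satisfies the hypotheses of Theorem 5.1. For a self-adjoint contraction $a\in M_{k(n)}$, let $a^{(n)}$ be the sequence with entry $a$ at $n$ and $0$ elsewhere. Put $f_n(a)=\operatorname{Re}\alpha(a^{(n)})(n)$.

**Claim 5.2.** *If $x=(x_n)$ is a self-adjoint contraction, then $(f_n(x_n))_n$ lifts $\Lambda(\pi(x))$.*

*Proof.* Let $b$ be a real lift of $\Lambda(\pi(x))$, and suppose that $|b(n)-f_n(x_n)|>\epsilon$ for all $n$ in an infinite set $S$. Each $S_j$ is finite, and each $n$ belongs to finitely many $S_j$. So we can shrink $S$ to an infinite set such that $n\notin S_j$ for distinct $n,j\in S$.

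Every infinite set contains an uncountable almost disjoint family, so we may also assume $S\in\mathscr J$. For $n\in S$ we have $\operatorname{Re}\alpha(xP_S)(n)=f_n(x_n)$. On the other hand $\alpha(xP_S)$ lifts $\Lambda(\pi(xP_S))=\pi(bP_S)$, a contradiction. ∎

The map $\Lambda$ is unital, contractive and $\ell_\infty/c_0$-linear. Choosing witnesses coordinate by coordinate, we deduce from Claim 5.2 that

- $f_n$ is eventually $\epsilon_n$-linear, with $\epsilon_n\to0$;
- $\limsup_n\sup|f_n|\le1$;
- $f_n(1)\to1$.

By Remark 3.7 and Lemma 2.2 there are Hermitian functionals $\ell_n$ with $\sup|f_n-\ell_n|\to0$. Then $\limsup\|\ell_n\|\le1$ and $\ell_n(1)\to1$, so $\|(\ell_n)_-\|\to0$. For large $n$, the states $(\ell_n)_+/\|(\ell_n)_+\|$ are defined, and they induce $\Lambda$. ∎

## 6. Some open questions

The proof of Theorem 4 uses inequality (2) on only one sequence of networks of bounded degree, and this sequence may depend on the space. A positive answer to the following would therefore answer Question 1. It is a version of a known problem on nonlinear spectral gaps (see [MN]).

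**Question 6.1.** Let $Y$ have finite cotype. Are there $d$ and $L$ such that (2) holds for $Y$ on arbitrarily large networks of degree at most $d$?

Claim 4.5 depends on conjugate functions in one variable, and we do not have a substitute in several.

**Question 6.2.** Are the polydisc algebras and the ball algebras $\mathcal K$-spaces?

The constant in Theorem 2 can be computed from the proof, but it is large. The constant in Theorem 5 was obtained by a compactness argument and is not explicit.

**Question 6.3.** What are the optimal constants in Theorems 2 and 5? Are they larger than in the abelian case?
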